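\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\J{\mathcal{J}}
\def\T{\mathcal{T}}
\def\R{\mathcal{R}}
\def\D{\mathcal{D}}
\def\s{\mathfrak{s}}
\def\m{\mathfrak{m}}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\cost}{cost}
\let\eps=\varepsilon
\newcommand{\step}[1]{\par\medskip\noindent\underline{#1}\ }

\begin{document}

\title{The isomorphism problem for $T,T^{-1}$ transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify up to isomorphism the $T,T^{-1}$ transformations with a Bernoulli fibre that are driven by a centered $\ZZ$-valued or $\ZZ^2$-valued cocycle over a subshift of finite type. Four numbers form a complete invariant: the dimension, the entropy of the base, the period of the cocycle, and the entropy of the fibre multiplied by the square root of the determinant of the covariance. In a given dimension, the same numbers decide which of these transformations are factors of which. As a consequence, Kalikow's transformation has roots of all orders.
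\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Ornstein's theorem \cite{Orn} classifies Bernoulli shifts by one number. The standard natural examples of Kolmogorov automorphisms that escape this theorem are the $T,T^{-1}$ transformations \cite{Wei,Kal}. In this work we prove an isomorphism theorem for them.

Let $(X,f,\mu)$ be a mixing subshift of finite type with an equilibrium state, let $h\colon X\to\ZZ^d$ be a centered step function, and let $(Y,g,\nu)$ be a probability preserving action of $\ZZ^d$. The associated $T,T^{-1}$ transformation acts on $Z=X\times Y$ by
\[
F(x,y)=\big(f(x),g^{h(x)}(y)\big)
\]
and preserves $\rho=\mu\otimes\nu$. We write $F^n(x,y)=(f^nx,g^{S_n(x)}y)$, so that $S_n$ is the walk with steps $h\circ f^k$. We consider the recurrent dimensions $d=1,2$, with $g$ Bernoulli.

P\`ene and Saussol \cite{PS} studied the returns of $F$ to small balls when $d=1$. They found several regimes, governed by the competition between the returns of the walk to $0$ and the returns of $g$. Which regime occurs depends on the metrics chosen on $X$ and $Y$. We ask what is left of the walk and of the fibre when only the measure preserving system $(Z,F,\rho)$ is given. The answer, stated in Section~\ref{secclass}, is that exactly four things are left:
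\begin{itemize}
\item the dimension $d$;
\item the entropy $\ent(f)$ of the base;
\item the period $q$ of the returns of the walk to $0$;
\item the number $\s=\ent(g)\sqrt{\det\Sigma}$, where $\Sigma$ is the asymptotic covariance of the walk.
\end{itemize}
Thus the subshift, the potential and the law of the steps are otherwise forgotten, and variance can be traded against fibre entropy. The period is remembered, although $F$ is mixing.

Earlier work on recurrent walks was aimed at telling these systems apart. Kalikow \cite{Kal} proved that the example built on the simple random walk is not loosely Bernoulli. Rudolph \cite{Rud} extended this to asymptotically Brownian cocycles. Den Hollander and Steif \cite{dHS} proved that planar random walks also give non-Bernoulli systems. The entropy of the fibre was shown to be an invariant of one-sided versions of $F$ in \cite{HHR,Ball}, and an invariant of isomorphisms that fix the base in \cite{Aar,DK}. The closest result is due to Austin \cite{Aus}: for $d=1$ and a fixed base and cocycle satisfying an invariance principle for local times, no factor map can increase $\ent(g)$. See also \cite{CV} for deterministic bases. In the opposite direction, Aaronson and Keane \cite{AK} constructed isomorphisms between random walks viewed as infinite measure preserving transformations, with no fibre. Our main contributions are the construction of isomorphisms between systems with different bases and fibres, and the invariance of the period, which completes the list.

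In Section~\ref{seciso} we construct the isomorphism from a suitable orbit equivalence of the fibres. We first couple the two walks at a tight distance, by a dyadic scheme in the spirit of \cite{KMT}, and then apply the category method of Burton and Rothstein (see \cite{BKS}) to such couplings. The orbit equivalence is built in Section~\ref{secfibre}. In Section~\ref{secobs} we prove that the four numbers are invariants. This rests on a lemma about spliced trajectories, proved in the appendix. Recombining pieces of trajectories, and reading the fibre along Cantor sets of times, are ideas present in \cite{Aus}, which builds on \cite{Kal}.

\section{Classification}\label{secclass}

Objects attached to a second transformation $F'$ carry a prime. We write $H$ for Shannon entropy and $\ent$ for dynamical entropy. The letters $C$ and $\kappa$ denote positive constants which may change from line to line.

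\begin{hypothesis}\label{hyp}
\begin{itemize}
\item[(I)] $(X,f,\mu)$ is a two-sided mixing subshift of finite type with the equilibrium state of a H\"older potential.
\item[(II)] $d\in\{1,2\}$, and $h\colon X\to\ZZ^d$ is centered and depends only on $x_0$.
\item[(III)] There are $q\ge1$ and a homomorphism $\chi\colon\ZZ^d\to\ZZ/q\ZZ$ with $\chi\circ h=1$, such that $e^{i\langle\theta,h\rangle}$ is cohomologous to a constant only if $e^{i\langle\theta,\cdot\rangle}$ is trivial on $\ker\chi$.
\item[(IV)] $(Y,g,\nu)$ is isomorphic to a Bernoulli $\ZZ^d$-shift, with $0<\ent(g)<\infty$.
\end{itemize}
\end{hypothesis}

For $q=1$, condition (III) is the usual aperiodicity. For $d=1$, condition (IV) holds when $Y$ is itself a mixing subshift of finite type with an equilibrium state \cite{Bow}, as in \cite{PS}.

We say that $F$ has \emph{independent steps} if $\mu=p^{\otimes\ZZ}$ and $h(x)=x_0$, where $p$ is centered and has a finite support which generates $\ZZ^d$. Then (III) holds with $q=\gcd\{n:\mu(S_n=0)>0\}$.

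We will use the following standard consequences of (I)--(III). The matrix $\Sigma=\lim n^{-1}\mathrm{Cov}(S_n)$ is invertible. The walk visits $o(n)$ sites in time $n$, so $\ent(F)=\ent(f)$ by the Abramov--Rokhlin formula. The return time $\tau=\min\{n\ge1:S_n=0\}$ is a.e.\ finite and $f^\tau$ is ergodic for $\mu$ (see \cite{Gui,AD}, applied to $f^q$).

\begin{theorem}\label{main}
Let $F$ and $F'$ satisfy Hypothesis~\ref{hyp}, and set $\s=\ent(g)\sqrt{\det\Sigma}$.
\begin{itemize}
\item[(a)] $F$ and $F'$ are isomorphic if and only if
\[
d=d',\qquad \ent(f)=\ent(f'),\qquad q=q',\qquad \s=\s'.
\]
\item[(b)] If $d=d'$, then $F'$ is a factor of $F$ if and only if
\[
\ent(f')\le\ent(f),\qquad q'\text{ divides }q,\qquad \s'\le\s .
\]
\end{itemize}
\end{theorem}

\begin{remark}
The uniform walk on $\{\pm1,\pm7\}$ in a scenery of $2^{13}$ equally likely colours is isomorphic to the uniform walk on $\{\pm7,\pm17\}$ in a scenery of $2^5$ equally likely colours. The uniform walk on $\{\pm1,\pm2\}$ has the same entropy, but no Bernoulli scenery of finite entropy makes it isomorphic to them.

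Transient random walks in independent sceneries are Bernoulli \cite{dHS}. Theorem~\ref{main} therefore completes the classification for all finitely supported irreducible random walks on $\ZZ^d$, $d\ge1$, in independent sceneries with finitely many colours.
\end{remark}

The proof splits into three results. Let $A\in GL_d(\RR)$, and let $\chi,\chi'$ be homomorphisms from $\ZZ^d$ onto the same group $\ZZ/q\ZZ$. An \emph{$(A,\chi,\chi')$-link} between two free ergodic actions $g,g'$ is a pair of measurable maps $\varphi\colon Y\to Y'$ and $\varphi'\colon Y'\to Y$ with the following properties. First, $\varphi_*\nu\ll\nu'$, and there is a cocycle $c$ such that, for all $v\in\ZZ^d$ and a.e.\ $y$,
\begin{gather}
\varphi(g^vy)=g'^{\,c(v,y)}\varphi(y),\qquad \chi'(c(v,y))=\chi(v),\label{link1}\\
\int|c(v,y)-Av|^{1/2}\,d\nu(y)\le C\log(2+|v|).\label{link2}
\end{gather}
Second, $\varphi'$ satisfies the same conditions with the two sides exchanged and $A$ replaced by $A^{-1}$. Third, $\varphi'\circ\varphi$ and $\varphi\circ\varphi'$ send a.e.\ point into its own orbit.

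\begin{theorem}\label{thmiso}
Let $F,F'$ satisfy (I)--(III) and have free ergodic fibres. Assume that $d=d'$, that $\ent(f)=\ent(f')$, that $q'$ divides $q$, and that the fibres admit an $(A,\chi\bmod q',\chi')$-link with $A\Sigma A^T=\Sigma'$. Then $F'$ is a factor of $F$. If $q=q'$, then $F$ and $F'$ are isomorphic.
\end{theorem}

Taking the identity as a link, we see that two bases with the same $\ent(f)$, $\Sigma$ and $\chi$ give isomorphic transformations for \emph{every} free ergodic fibre.

\begin{theorem}\label{thmlink}
For all $A,\chi,\chi'$ as above, two Bernoulli $\ZZ^d$-shifts with $\ent(g)=|\det A|\ent(g')\in(0,\infty)$ admit an $(A,\chi,\chi')$-link.
\end{theorem}

\begin{theorem}\label{thmobs}
Let $F,F'$ satisfy Hypothesis~\ref{hyp} and have independent steps. If $F'$ is a factor of $F$, then $d'\le d$. If moreover $d'=d$, then $\s'\le\s$ and $q'$ divides $q$.
\end{theorem}

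\begin{proof}[Proof of Theorem~\ref{main}]
If the four numbers agree, apply Theorems~\ref{thmlink} and~\ref{thmiso} with $A=\Sigma'^{1/2}\Sigma^{-1/2}$. This gives sufficiency in (a).

Every value of $(d,\ent(f),q,\s)$ is realized with independent steps. Indeed, the centered laws with support $\{\chi=1\}\cap[-N,N]^d$ form a convex set, on which the entropy takes any given positive value once $N$ is large. The fibre is then chosen to adjust $\s$. By sufficiency in (a), we may replace $F$ and $F'$ by such models. Necessity in (a) and (b) now follows from Theorem~\ref{thmobs} and from $\ent(F)=\ent(f)$.

Assume finally the conditions in (b). By (a), $F$ is the product of a possibly trivial Bernoulli shift and a model with invariants $(d,\ent(f'),q,\s)$. Passing to a Bernoulli factor of the fibre lowers $\s$ to $\s'$. Theorems~\ref{thmlink} and~\ref{thmiso} then give a factor map onto $F'$.
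\end{proof}

\begin{corollary}
Every transformation satisfying Hypothesis~\ref{hyp}, in particular Kalikow's, has a $k$-th root for every $k\ge1$.
\end{corollary}

\begin{proof}
Take $e\in\ZZ^d$ with $\chi(e)=1$. As above, there is a finitely supported centered law on $e/k+\ker\chi$, of entropy $\ent(f)/k$, such that the differences of its atoms generate $\ker\chi$. Let $R$ be the $T,T^{-1}$ transformation built on this law and on a Bernoulli action of $\frac1k\ZZ^d$. Then $R^k$ satisfies Hypothesis~\ref{hyp}, with period $q$ and base entropy $\ent(f)$. The entropy of its fibre can be chosen to match $\s$, and then $R^k$ is isomorphic to $F$.
\end{proof}

\section{Construction of the isomorphism}\label{seciso}

This section is devoted to Theorem~\ref{thmiso}.

\subsection{Bridges}

Write $x^-=(x_t)_{t<0}$ and $x^+=(x_t)_{t\ge0}$, with laws $\mu^-$ and $\mu^+$. We have $\mu=\psi\cdot(\mu^-\otimes\mu^+)$ for a H\"older function $\psi$. Let $\gamma_n(v)$ be $q\,1_{\{\chi(v)=n\}}$ times the density of the Gaussian law $\mathcal N(0,n\Sigma)$ at $v$. The local limit theorem for the transfer operator (\cite{GH}; see also \cite[Section~4]{PS} for the error term) states that, for H\"older $w$,
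\begin{equation}\label{llt}
\EE_\mu\big[1_{\{S_n=v\}}\,w((f^nx)^-)\,\big|\,x^-\big]=\gamma_n(v)\,\mu^-(w)+O\big(\|w\|\,n^{-\frac{d+1}2}\big),
\end{equation}
uniformly in $v$ and $x^-$. We also use the classical bound
\begin{equation}\label{tail}
\mu(|S_n|>t\sqrt n)\le Ce^{-\kappa t^2},
\end{equation}
which holds for the Birkhoff sums of any centered H\"older function.

A \emph{bridge} of length $n$ and displacement $v$ is the law of $(x_0,\dots,x_{n-1})$ given $S_n=v$ and all the other coordinates, or any mixture of such laws with the same $n$ and $v$. We call $v$ \emph{moderate} if $\chi(v)=n$ and $|v|\le K\sqrt n(\log n)^{1/4}$, where $K$ is an arbitrary fixed constant. We write $\eps_n$ for any quantity which is $O(e^{-\kappa\sqrt{\log n}})$. Note that $\sum_k|\eps_{2^k}|<\infty$.

\begin{lemma}\label{bridge}
The following statements hold uniformly over bridges with moderate displacement.
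\begin{itemize}
\item[(a)] For length $2n$ and displacement $v$, the variable $S_n-v/2$ can be coupled with $\mathcal N(0,n\Sigma/2)$ so that they differ by $O(1)$ with probability $1-\eps_n$.
\item[(b)] Start two bridges of length $n$ from points with the same value of $\chi$. Suppose that their initial points, and also their final points, are $O(n^{1/3})$ apart. Then they can be coupled so that, with probability $1-\eps_n$, they have the same symbols and the same positions on $[r,n-r)$, where $r=\lfloor n^{5/6}\rfloor$.
\item[(c)] The frequency of any fixed word converges in probability to its $\mu$-measure as $n\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
We may fix the outer coordinates. Apply \eqref{llt} with $w=\psi(\cdot,(f^nx)^+)$. The probability of $\{S_n=v\}$ given the outer coordinates is then $\gamma_n(v)+O(n^{-(d+1)/2})$. For moderate $v$ we have $\gamma_n(v)\ge n^{-d/2}e^{-C\sqrt{\log n}}$. Since $\psi$ is bounded, (c) follows from \eqref{tail}.

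For (a), let $|v_1-v/2|\le\sqrt n(\log n)^{1/4}$ and $\chi(v_1)=n$. By two applications of \eqref{llt}, the midpoint equals $v_1$ with probability
\[
(1+\eps_n)\,\gamma_n(v_1)\gamma_n(v-v_1)/\gamma_{2n}(v).
\]
Up to a factor $1+\eps_n$, this is the $\mathcal N(v/2,n\Sigma/2)$-measure of a fundamental cell of $\ker\chi$ placed at $v_1$. These cells have total measure $1-\eps_n$.

For (b), consider a bridge from $a$ to $b$. The probability that its first $r$ steps, or its last $r$ steps, have a sum larger than $\sqrt r(\log n)^{1/3}$ is at most
\[
Ce^{-\kappa(\log n)^{2/3}}n^{-d/2}/\gamma_n(b-a)=\eps_n .
\]
Let $\omega$ be a word of length $n-2r$ leading from $v_1$ to $v_2$, with $\chi(v_1-a)=r$ and with $|v_1-a|$ and $|b-v_2|$ at most $2\sqrt r(\log n)^{1/3}$. The probability of $\omega$ given the past has H\"older norm $O(\mu(\omega))$. Hence, by \eqref{llt} on the last $r$ steps and then on the first $r$ steps, the bridge is at $v_1$ at time $r$ and reads $\omega$ with probability
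\[
(1+\eps_n)\,\gamma_r(v_1-a)\,\mu(\omega)\,\gamma_r(b-v_2)/\gamma_n(b-a).
\]
Moving $a$ and $b$ by vectors of $\ker\chi$ of size $O(n^{1/3})$ changes this by a factor $1+\eps_n$. So the middle parts of the two bridges are $\eps_n$-close in total variation.
\end{proof}

The next lemma is the usual step by step coupling of Ornstein theory.

\begin{lemma}\label{seq}
Let $(G,B)$ and $(G,B')$ be stationary processes indexed by $\ZZ$, with the same law for $G$, and with $B_j,B'_j$ discrete. Let $\cost(G,B_0,B'_0)\in[0,1]$ be measurable. Suppose that the law of $B_0$ given $(G,B_{<0})$ and the law of $B'_0$ given $(G,B'_{<0})$ always have a coupling of mean cost at most $\delta(G,B_{<0})$. Then there is a stationary process $(G,B,B')$ with the two given marginals and with mean cost at most $\EE\delta$.
\end{lemma}

\begin{proof}
Draw $G$, then the two pasts conditionally independently, and then the pairs $(B_j,B'_j)$, $j\ge0$, successively with these couplings. Take a weak limit of the averages of the shifted laws. The mean cost passes to the limit by Lusin's theorem, since the law of $G$ is fixed.
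\end{proof}

\begin{lemma}\label{product}
An $F$-invariant probability whose $X$-marginal is $\mu$ and whose $Y$-marginal is absolutely continuous with respect to $\nu$ equals $\rho$. In particular $F$ is ergodic.
\end{lemma}

\begin{proof}
The measure is preserved by $F^\tau(x,y)=(f^\tau x,y)$. Since $f^\tau$ is ergodic, the conditional law of $x$ given $y$ is $\mu$. The measure is thus a product $\mu\otimes\nu_1$. Then $\nu_1$ is invariant under $g^v$ for all values $v$ of $h$, and these generate $\ZZ^d$. Hence $\nu_1=\nu$ by ergodicity.
\end{proof}

\subsection{A space of joinings}

We may assume that the fibres are continuous actions on compact metric spaces. Let $\J$ be the set of laws $\lambda$ of triples $(z,z',u)\in Z\times Z'\times\ZZ^d$ such that $(z,z')$ is an ergodic joining of $F$ and $F'$ and
\begin{equation}\label{rel}
y'=g'^{\,u}\varphi(y).
\end{equation}
We give $\J$ the weak topology. Since the marginals on $Z$ and $Z'$ are fixed, convergence means convergence on all measurable sets $E\times E'\times\{v\}$. Condition \eqref{rel} says that certain sets of this form are null, so it is closed. Ergodicity is a $G_\delta$ condition. Hence $\J$ is a Baire space.

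Relation \eqref{rel} can be rewritten as $y=g^{u'}\varphi'(y')$, where $u'$ is a measurable function of $(y,u)$ and $u$ is a measurable function of $(y',u')$. So $\J$ and its topology are unchanged when the two systems are exchanged.

Set $u_t=u\circ(F\times F')^t$. By freeness,
\begin{equation}\label{cohom}
S'_t=c(S_t,y)+u_t-u_0\qquad\lambda\text{-a.s.}
\end{equation}
It follows that $\EE_\lambda|u_1-u_0|^{1/2}<\infty$, and that $\chi'(u)$ is invariant, hence constant.

\begin{proposition}\label{nonempty}
The space $\J$ is not empty.
\end{proposition}

\begin{proof}
Let $z$ have law $\rho$ and set $V_t=c(S_t,y)$, so that $\chi'(V_t)=t$. Let $\theta$ be an independent uniform $2$-adic integer and let $\D_k=\{t:t\equiv\theta\bmod 2^k\}$. Denote by $G^k$ the data formed by $\theta$, the points $g^{S_t}y$ for $t\in\D_k$, and the increments of $S$ along $\D_k$.

We define the law of a sequence $W^k_t=(x^k_t,V^k_t)$ of symbols of $X'$ and positions. We require $V^k=V$ on $\D_k$. Given $G^k$, the blocks between consecutive points of $\D_k$ are independent. Each has the law $\mu'$ conditioned on the required displacement, and the position follows the steps $h'(x^k_t)$. If the displacement is impossible, we use a fixed word and let the position jump at the end of the block.

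We couple $W^k$ with $W^{k+1}$. Put $n=2^k$. We work on the event $0\in\D_{k+1}$, on which the time shift by $2n$ acts, and transport the result to the other positions of the grid. We use Lemma~\ref{seq} with $G=G^{k+1}$. The variable $B_j$ consists of the midpoint of $S$ and of the piece of $W^k$ in the $j$-th block of length $2n$, and $B'_j$ is the piece of $W^{k+1}$. Positions are counted from the beginning of the block.

Given $(G,B_{<0})$, the variable $S_n$ is the midpoint of a bridge for $\mu$. By \eqref{tail}, \eqref{link2} and the independence of $x$ and $y$, with probability $1-\eps_n$ the displacements $S_n$ and $S_{2n}$ are moderate and
\[
|V_n-AS_n|+|V_{2n}-AS_{2n}|\le n^{1/3}.
\]
By Lemma~\ref{bridge}(a) and $A\Sigma A^T=\Sigma'$, we can couple both $A(S_n-S_{2n}/2)$ and $V^{k+1}_n-V_{2n}/2$ with the same Gaussian variable. Then $|V^{k+1}_n-V_n|=O(n^{1/3})$ with probability $1-\eps_n$. We apply Lemma~\ref{bridge}(b) to the first halves of the two pieces, and then to the second halves. The mean proportion of times at which the pieces differ is $\eps_n$.

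Lemma~\ref{seq} gives a stationary coupling. We join it to the variables already constructed, relatively independently over $(G,B)$. By induction, the processes $(F^tz,x^k_t,V^k_t-V_t)_t$ are jointly stationary and
\[
\PP(W^k_t\ne W^{k+1}_t)=\eps_{2^k}.
\]
By the Borel--Cantelli lemma, each $W^k_t$ is eventually equal to some $(x'_t,V^\infty_t)$, and $V^\infty$ has increments $h'(x'_t)$. The position of $0$ in its block is uniform, so $x'$ has law $\mu'$ by Lemma~\ref{bridge}(c).

Set $u=V_0^\infty$ and define $y'$ by \eqref{rel}. The law of $(z,z')$ is $F\times F'$-invariant by \eqref{link1}, and $z'$ has law $\rho'$ by Lemma~\ref{product}. Almost every ergodic component belongs to $\J$.
\end{proof}

\begin{proposition}\label{dense}
For $\eps>0$, let $\mathcal O_\eps$ be the set of $\lambda\in\J$ under which $(x'_0,u)$ coincides with some measurable function of $z$ with probability greater than $1-\eps$. Then $\mathcal O_\eps$ is open and dense.
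\end{proposition}

\begin{proof}
Openness follows from the description of the topology. Fix $\lambda\in\J$. We will copy $\lambda$ approximately inside $Z$, and then repair the copy so that \eqref{cohom} holds exactly.

\step{Step 1: An approximate copy.}
We use the residual form of Sinai's theorem \cite{BKS}: if an ergodic system and a Bernoulli system have the same finite entropy, then the graphs of factor maps from the first onto the second are dense among their ergodic joinings. This applies to $F$ and $f'$, which is Bernoulli \cite{Bow}.

We claim that there is a sequence, indexed by $i$, of factor maps $\hat x\colon Z\to X'$ and functions $\hat u\colon Z\to\ZZ^d$ such that, with $\hat u_t=\hat u\circ F^t$,
\begin{equation}\label{copy}
(z,\hat x,(\hat u_t))\xrightarrow[i\to\infty]{\text{law}}(z,x',(u_t)),\qquad\sup_i\EE|\hat u_1-\hat u_0|^{1/2}<\infty .
\end{equation}
To see this, replace $u$ by its nearest point $\bar u$ in a large cube of $\ZZ^d$. This does not increase $|u_1-u_0|$. Fix a fine finite partition $\mathcal P$ of $Z$ and a large integer $N$. Choose $\hat x$ so that the names of length $N$ of $(\mathcal P,\hat x_0)$ and of $(\mathcal P,x'_0)$ have laws within $1/N$ of each other. Take a Rokhlin tower in $Z$ of height $N$ and measure at least $1-1/N$, whose base is independent of the first of these names. Cut the part of the base carrying each name according to the conditional law of $(\bar u_0,\dots,\bar u_{N-1})$ under $\lambda$. Define $\hat u$ on the levels accordingly, and set $\hat u=0$ off the tower.

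The names of length $\ell$ of $(\mathcal P,\hat x_0,\hat u)$ and of $(\mathcal P,x'_0,\bar u)$ then have laws within $O(\ell/N)$. A diagonal choice gives \eqref{copy}.

\step{Step 2: The blocks of the copy are almost bridges.}
Fix $n$; in Steps 2 and 3, $o(1)$ refers to $i\to\infty$. Let $B_j$ be the word of $\hat x$ on $[jn,(j+1)n)$ and let $s_j$ be its displacement. Set
\[
\hat V_t=c(S_t,y)+\hat u_t,\qquad \hat s_j=\hat V_{(j+1)n}-\hat V_{jn}.
\]
By \eqref{cohom} and \eqref{copy}, with probability $1-o(1)$ the increments of $\hat V$ on $[0,n]$ are the steps of $B_0$. Thus $\hat s_0-s_0$ vanishes with probability $1-o(1)$, and it has a bounded moment of order $1/2$. Hence $H(\hat s_0-s_0)=o(1)$. Pinsker's formula for $F^n$ gives
\begin{align*}
H(B_0\mid B_{<0},s,\hat s)&=\ent(B,\hat s)-\ent(s,\hat s)\\
&\ge\ent(B)-\ent(s)-o(1)=H(B_0\mid B_{<0},s)-o(1).
\end{align*}
The law of $B_0$ given $(B_{<0},s)$ is a bridge for $\mu'$ with displacement $s_0$. By Pinsker's inequality, the law of $B_0$ given $(B_{<0},s,\hat s)$ is at mean total variation distance $o(1)$ from it.

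\step{Step 3: Repair.}
Under $\lambda$, set $D_j=u_{jn}-\hat u_{jn}$ and $G=(s,\hat s,D)$. By \eqref{cohom},
\[
s'_j:=\hat s_j+D_{j+1}-D_j
\]
has exactly the law of the sequence of block displacements under $\mu'$. From $\lambda$ we keep only the law of $G$. We join $G$ with $z$ relatively independently over $(s,\hat s)$. We also join $G$ with the blocks $B'_j$ of a point $\tilde x$ of law $\mu'$, relatively independently over $s'$.

Step 2 now describes the law of $B_0$ given $(G,B_{<0})$. The law of $B'_0$ given $(G,B'_{<0})$ is a bridge with displacement $s'_0$. Start $B_0$ from $0$ and $B'_0$ from $D_0$, and take as cost the proportion of times at which their symbols or positions differ. Outside an event of probability at most
\[
\eta_n+o(1),\qquad \eta_n:=\eps_n+4\lambda(|u|>n^{1/3}),
\]
the displacement $s_0=\hat s_0$ is moderate, $|D_0|,|D_1|\le2n^{1/3}$, and $\chi'(D_0)=0$. The last equality comes from \eqref{copy}, since $\chi'(u)$ is constant.

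Lemmas~\ref{bridge}(b) and~\ref{seq} give a coupling of mean cost at most $\eta_n+\eps_n+o(1)$. We extend it to $z$ relatively independently over $(G,B)$. For $jn\le t\le(j+1)n$, set
\[
\tilde u_t=\hat V_{jn}+D_j+\sum_{l=jn}^{t-1}h'(\tilde x_l)-c(S_t,y).
\]
The definition of $s'_j$ makes this consistent at the ends of the blocks. So $(\tilde x,\tilde u)$ satisfies \eqref{cohom} at all times. The mean proportion of $t\in[0,n)$ with $(\tilde x_t,\tilde u_t)\ne(\hat x_t,\hat u_t)$ is at most $\eta_n+\eps_n+o(1)$.

\step{Step 4: Conclusion.}
Set $\tilde y=g'^{\,\tilde u_0}\varphi(y)$. The law of $(z,(\tilde x,\tilde y))$ is invariant under $(F\times F')^n$. Its average over $n$ shifts is a joining of $F$ and $F'$ by Lemma~\ref{product}. Some ergodic component $\tilde\lambda\in\J$ therefore satisfies
\[
\tilde\lambda\big((x'_0,u)\ne(\hat x_0(z),\hat u(z))\big)\le\eta_n+\eps_n+o(1).
\]
Let $n$ tend to infinity slowly with $i$. Then $\tilde\lambda\in\mathcal O_\eps$ eventually, and $\tilde\lambda\to\lambda$ by \eqref{copy} and \eqref{rel}.
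\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmiso}]
By Propositions~\ref{nonempty} and~\ref{dense}, the set $\bigcap_k\mathcal O_{1/k}$ is residual in a nonempty Baire space. For its elements, $x'$ and $u$, hence also $y'$, are functions of $z$. This gives a factor map. If $q=q'$ the assumptions are symmetric, so $z$ is a function of $z'$ on another residual set. A joining in both sets is an isomorphism.
\end{proof}

\section{Study of the fibres}\label{secfibre}

We now prove Theorem~\ref{thmlink}. The obvious way to match two lattices is to round an affine map $v\mapsto Av+b$. But the phase $b$ is a rotation factor, and a Bernoulli shift has none. We remove it by letting random markers reset the phase at all scales. We use the theorems of Ornstein and Weiss \cite{OW}: factors of Bernoulli $\ZZ^d$-shifts, of finite or infinite entropy, are Bernoulli, and Bernoulli $\ZZ^d$-shifts are classified by entropy.

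\begin{proof}[Proof of Theorem~\ref{thmlink}]
Fix $e,e'$ with $\chi(e)=\chi'(e')=1$, and let
\[
\Gamma=\{(n,n')\in\ZZ^d\times\ZZ^d:\chi(n)=\chi'(n')\}.
\]
Let $P=[-1,1)^d$ and $L_k=L^{2^k}$, where $L$ is large. Constants do not depend on $L$. Let $\Pi_k$, $k\ge1$, be independent Poisson processes on $\RR^d$ of intensities $1/\mathrm{Leb}(L_kP)$. Each point carries an independent uniform label in $\{0,\dots,q-1\}$.

\step{Step 1: Resetting the phase.}
Given $K\ge1$ and $b\in\RR^d$, we define bijections $\Psi_K,\dots,\Psi_0$ of $\RR^d$, starting from $\Psi_K(v)=Av+b$. Suppose that $\Psi_k$ is defined. For $m\in\Pi_k$ with label $j$, set
\[
m'=\Psi_k(m),\qquad\alpha=\lfloor m\rfloor+je,\qquad\alpha'=\lfloor m'\rfloor+j'e',
\]
where the label $j'$ is chosen so that $(\alpha,\alpha')\in\Gamma$.

Call $m$ \emph{active} if it is the only point of $\Pi_k$ in $m+3L_kP$ and if $\Psi_k$ is affine on this set, with linear part $A$. In that case we view the box $m+L_kP$ as a torus and rotate it by the bounded vector
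\[
w=A^{-1}(\alpha'-\Psi_k(\alpha)).
\]
These boxes are disjoint. Let $v\mapsto v+\sigma_k(v)$ be the map that performs all these rotations and fixes the other points. We set $\Psi_{k-1}(v)=\Psi_k(v+\sigma_k(v))$. Then
\begin{equation}\label{reset}
\Psi_{k-1}(v)=\alpha'+A(v-\alpha)
\end{equation}
in each active box, except within a bounded distance of its boundary. Moreover
\begin{equation}\label{sum}
\Psi_0(v)=Av+b+A\sum_{k\le K}\sigma_k(v).
\end{equation}
An active box of level $k$ is at distance at least $L_k$ from the other ones and from the discontinuities of $\Psi_k$. So $\Psi_0$ has a bounded number of affine pieces in any ball of fixed radius.

The construction is symmetric. Given $b$ and the higher levels, $\Psi_k$ is a fixed bijection which multiplies volumes by $|\det A|$. Hence the points $m'$, with labels $j'$, form independent uniformly labelled Poisson processes $\Pi'_k$, whose law does not depend on $b$. The inverses $\Psi_k^{-1}$ are obtained from the $\Pi'_k$ by the same rule, with $A^{-1}$ and $AP$ in place of $A$ and $P$. Indeed $m'$ is active exactly when $m$ is, and its box is rotated by $-Aw$.

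\step{Step 2: The initial phase is forgotten.}
Let $N_k$ be the $C$-neighbourhood of the boundaries of all the boxes $m+L_kP$, $m\in\Pi_k$. Outside $N_k$, the function $\sigma_k$ is locally constant and bounded by $C$. Everywhere, it is bounded by $CL_k$. A given ball of radius $R\ge1$ meets $N_k$ with probability at most $CR/L_k$. Therefore
\[
\EE|\sigma_k(v)-\sigma_k(0)|^{1/2}\le CL_k^{-1/2}+C\min\big(1,(1+|v|)/L_k\big).
\]
By \eqref{sum}, uniformly in $K$ and $b$,
\begin{equation}\label{moment}
\EE|\Psi_0(v)-\Psi_0(0)-Av|^{1/2}\le C\log(2+|v|).
\end{equation}

Since $\sum_kL_k/L_{k+1}<\infty$, almost surely, for all large $k$, the set $4L_kP$ meets no $N_l$ with $l>k$. The events that $\Pi_k$ has exactly one point in $4L_kP$, and that this point lies in $\frac12L_kP$, are independent and have the same positive probability. So both properties hold for infinitely many $k$.

For such a $k$ and any $K\ge k$, this point is active, and \eqref{reset} holds on $\frac14L_kP$. There $\Psi_{k-1}$ is determined by $\Pi_k$, up to the addition of an element of $\ker\chi'$. Now $\Psi_{l-1}(v)$ depends only on $\Pi_l$ and $\Psi_l$ in $v+4L_lP$, and the rule commutes with such additions. We conclude that, on each bounded set and modulo $\ker\chi'$, the map $\Psi_0$ is eventually independent of $K$ and $b$.

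\step{Step 3: The two actions.}
For $n\in\ZZ^d$, let $c(n)$ be the point of $\{\chi'=\chi(n)\}$ nearest to $\Psi_0(n)$, ties being broken lexicographically. Define $c'$ in the same way from $\Psi_0^{-1}$. Let $M$ be the configuration in $\Gamma$ formed by the points $(n,c(n))$ and the points $(c'(n'),n')$, the two kinds being distinguished. Its row $\{n\}\times\ZZ^d$ contains a bounded number of points and is determined by $\Psi_0$ near $n$. The same holds for columns and $\Psi_0^{-1}$.

Let $\m_K$ be the distribution of $M$ when $b$ is distributed according to Lebesgue measure. It is invariant under translation by $\Gamma$. By the symmetry in Step 1,
\begin{equation}\label{two}
\m_K=q\sum_{v\in\ker\chi'}\big(\nu_K+(0,v)\big)=q|\det A|\sum_{v\in\ker\chi}\big(\nu'_K+(v,0)\big),
\end{equation}
where $\nu_K$ and $\nu'_K$ are probabilities on $\{c(0)=0\}$ and $\{c'(0)=0\}$, and $+$ denotes translation.

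By Step 2, the rows of $M-(0,c(0))$ stabilize to functions of $(\Pi_k)$. Likewise, the columns of $M-(c'(0),0)$ stabilize to functions of $(\Pi'_k)$. So $\nu_K$ and $\nu'_K$ have limits $\nu$ and $\nu'$. Evaluate \eqref{two} on a cylinder event which prescribes at least one point of $M$. Rows and columns have bounded size, so both sums converge by dominated convergence. Hence $\nu$ and $\nu'$ are the normalized restrictions of a single $\Gamma$-invariant measure $\m$ to
\[
Y=\{c(0)=0\}\quad\text{and}\quad Y'=\{c'(0)=0\}.
\]
We now give independent colours, with a common finite law, to the points $(n,c(n))$, and keep the same notation. Define
\begin{align*}
g^nM&=M-(n,c(n)),&\varphi(M)&=M-(c'(0),0)&&\text{on }Y,\\
g'^{\,n'}M&=M-(c'(n'),n'),&\varphi'(M)&=M-(0,c(0))&&\text{on }Y'.
\end{align*}
Each action is a factor of Poisson processes and independent colours, so it is Bernoulli. The maps $\varphi,\varphi'$ are piecewise translations by elements of $\Gamma$, so $\varphi_*\nu\ll\nu'$ and $\varphi'_*\nu'\ll\nu$. We have
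\[
\varphi(g^nM)=g'^{\,c(n)}\varphi(M),\qquad\varphi'\varphi(M)=g^{c'(0)}M,
\]
and \eqref{link2} follows from \eqref{moment} and Fatou's lemma. The symmetric statements also hold. It remains to adjust the entropies; they will be positive, so that the actions are free.

\step{Step 4: Entropies.}
The action $g$ is generated by the variable $\xi$ which records the row $0$ and the values of $c$ on the unit vectors. Apart from a colour, $\xi$ consists of a bounded number of vectors. By the bounds on $\sigma_k$ and $N_k$, their moments of order $1/2$ are bounded uniformly in $L$.

Forget the colours, and fix a cube $\Lambda$ of side $R$ centered at $0$. As $L\to\infty$, with probability tending to one no $N_k$ comes near $\Lambda$. The $\xi$-name on $\Lambda$ is then one of those produced by the maps $v\mapsto Av+b$. There are at most $CR^C$ such names, since they correspond to the cells cut out by $O(R^d)$ hyperplanes in a bounded set of phases $b$. By the moment bound, the exceptional event contributes $o(1)$ to the entropy of the name.

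Taking $R$ large and then $L$ large, the uncoloured action has arbitrarily small entropy. The colours add their Shannon entropy to it. Thus $\ent(g)$ can be any number in $(0,\infty)$.

Finally, let $\xi'$ be the analogous generator of $g'$, which has finite entropy, and let $\Lambda'=\ZZ^d\cap(1+\eps)A\Lambda$. Let $R\to\infty$. We use the Shannon--McMillan theorem and $\varphi_*\nu\ll\nu'$. Outside a set of $\nu$-measure $o(1)$, the pair formed by $c'(0)$ and the $\xi'$-name of $\varphi(M)$ on $\Lambda'$ takes at most $e^{(\ent(g')+\eps)|\Lambda'|}$ values. This pair determines the columns of $M$ indexed by $\Lambda'$. By \eqref{link2}, it therefore determines the $\xi$-name on $\Lambda$ up to a mean proportion $o(1)$ of errors. Hence
\[
\ent(g)\le(1+\eps)^d|\det A|\,(\ent(g')+\eps).
\]
Letting $\eps\to0$ and using symmetry, we get $\ent(g)=|\det A|\ent(g')$.
\end{proof}

\section{Obstructions to factor maps}\label{secobs}

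In this section we prove Theorem~\ref{thmobs}. Both transformations have independent steps, and both fibres are fields of independent colours with finitely many values. We fix a factor map $\Phi$ from $F$ to $F'$, and we view $x'$, $y'$ and $S'$ as functions on $Z$.

Let $a_n=\sum_{t<n}\mu(S_t=0)$, and let $r_n$ be the mean number of sites visited before time $n$. Classically \cite{DE,Spi}, $n/a_n\le r_n\le2n/a_n$ and
\begin{equation}\label{range}
r_n\sim\sqrt{\det\Sigma}\,\sqrt{8n/\pi}\quad(d=1),\qquad r_n\sim\sqrt{\det\Sigma}\,\frac{2\pi n}{\log n}\quad(d=2).
\end{equation}
In particular $a_n\le C\sqrt n$. We will often use
\begin{equation}\label{pairs}
\EE\,\#\{(s,t)\in[0,n)^2:S_s=S_t\}\le2na_n .
\end{equation}

\subsection{Sampling and splicing}

We need a random set of times which is well spread, but on which the walk is cheap to describe. Let $k_0\ge1$ and $2^{3k_0/4}\le a\le C\sqrt n$. Set $Q_k=\min(1,2^{3k/4}/a)$. For each $k\ge k_0$, keep each dyadic interval of length $2^k$ independently with probability $Q_k/Q_{k+1}$. An interval \emph{survives} if it and all its ancestors are kept. An \emph{$(a,k_0)$-sample} $\T$ is the trace on $[0,n)$ of the union of the surviving intervals of length $2^{k_0}$. This is a fractal percolation. Conditioning on $\T$ means conditioning on all these choices.

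\begin{lemma}\label{sample}
Let $Q=Q_{k_0}$, and let $S$ be a walk independent of $\T$. Put $\omega(s,t)=a2^{-3k/4}$, where $k\ge k_0$ is minimal such that $s$ and $t$ lie in the same dyadic interval of length $2^k$.
\begin{itemize}
\item[(a)] We have $\PP(t\in\T)=Q$ and $\PP(s,t\in\T)\le Q^2(1+\omega(s,t))$. Moreover
\[
\EE\sum_{s,t<n:\,S_s=S_t}\omega(s,t)\le C2^{-k_0/4}na.
\]
\item[(b)] The positions of $S$ at the left ends of the surviving intervals of length $2^{k_0}$ have entropy at most $C2^{-k_0/5}n/a$ given $\T$.
\end{itemize}
\end{lemma}

A \emph{letter} is either a pair (step, colour) or a blank. The word of a point $z$ has letters $(x_t,y(S_t))$. A random word is \emph{regular} if it has no blank, if its steps are independent with law $p$, and if it shows the same colour whenever its walk is at the same site. A \emph{random half at scale $m$} is a set $I\subset[0,n)$ which contains each block $[jm,(j+1)m)\cap[0,n)$ independently with probability $1/2$. Given three words $w^1,w^2,w^3$, we call $t$ a \emph{mismatch} if $t\in I$ and $w^3_t\ne w^1_t$, or if $t\notin I$ and $w^3_t\ne w^2_t$.

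\begin{lemma}\label{splice}
For every $\eps>0$ there is $\delta\in(0,\eps)$ with the following property. Let $a_m\le\delta a_n$. Let $w^1,w^2,w^3$ be random words of length $n$, with $w^1$ and $w^3$ regular. Let $I$ be a random half at scale $m$ which is independent of the steps of $w^1$, and also independent of the steps of $w^3$. Suppose that the mean number of mismatches is at most $\delta n$.

Then there are an auxiliary variable $\T$, independent of all these, and a discrete variable $\Delta$ with $H(\Delta\mid\T)\le\eps r_n$, such that $\Delta$, $\T$, $I$ and the steps of $w^1$ and $w^2$ determine a set of pairs $(t,s)\in I\times I^c$ for which:
\begin{itemize}
\item $w^1_t$ and $w^2_s$ have the same colour;
\item the sites $S^1_t$ cover the range of the walk of $w^1$, except for at most $\eps r_n$ sites on average.
\end{itemize}
\end{lemma}

Both lemmas are proved in the appendix. We apply Lemma~\ref{splice} to the walk of $F'$.

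\subsection{The dimension and the number $\s$}

For a fixed one-dimensional walk, the next statement goes back to Austin \cite{Aus}.

\begin{proposition}\label{propent}
If $d\le d'$, then $\ent(g')\,r'_n\le\ent(g)\,r_n+o(r'_n)$.
\end{proposition}

\begin{proof}
Let $m=\lceil(a'_n)^{3/2}\rceil$. Then $a_m=o(a_n)$ and $a'_m=o(a'_n)$. The skeleton $(S_{jm})_{0\le j\le\lceil n/m\rceil}$ has entropy $O(\frac nm\log m)=o(r'_n)$.

Given the skeleton, the blocks of length $m$ are independent. Let $\lambda_v$ be the conditional mean number of blocks which visit $v$ before time $n$. Then $v$ is visited with conditional probability at least $1-e^{-\lambda_v}\ge\lambda_v/(1+\lambda_v)$.

Fix $K$ and let $E=\{v:\lambda_v\ge K\}$. We get $\EE|E|\le(1+1/K)r_n$. We also get that the mean number of pairs (block, site outside $E$ visited by this block) is at most $(1+K)r_n$. By \eqref{pairs} and the Cauchy--Schwarz inequality, the mean time spent outside $E$ is $O(\sqrt{r_n\,na_m})=o(n)$.

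Let $U$ consist of the skeleton and of the colours of $y$ on $E$. Then
\[
H(U)\le(1+1/K)\ent(g)\,r_n+o(r'_n).
\]
Take $z^1,z^2$ of law $\rho$, with the same value of $U$ and conditionally independent given $U$. Take an independent random half $I$ at scale $m$. Obtain $z^3$ from $z^1$ by replacing the steps in the blocks outside $I$ by those of $z^2$. Given $I$, the point $z^3$ has law $\rho$. Let $w^i$ be the word of $\Phi(z^i)$ on $[0,n)$.

Fix $\eps$ and the corresponding $\delta$. By recurrence, the letters generate the $\sigma$-algebra of $Z$. So there is $\ell$ such that, outside a set of measure $\delta/4$, the letter of $\Phi(z)$ at time $0$ is a function of the letters of $z$ on $[-\ell,\ell]$. The letters of $z^3$ agree with those of $z^1$ on $I$. They agree with those of $z^2$ outside $I$, whenever the walk is in $E$. The mean number of mismatches is thus at most $\frac34\delta n+o(n)$, and Lemma~\ref{splice} applies.

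Since $(I,\T)$ is independent of $(w^1,w^2)$, we obtain
\[
H(w^1\mid\text{steps of }w^1,\ w^2)\le C\eps r'_n .
\]
On the other hand $H(w^1\mid\text{steps of }w^1)=\ent(g')r'_n$, and the mutual information of $w^1$ and $w^2$ is at most $H(U)$. Hence $\ent(g')r'_n\le H(U)+C\eps r'_n$ for large $n$. Since $r_n=O(r'_n)$, we conclude by letting $\eps\to0$ and $K\to\infty$.
\end{proof}

\subsection{The period}

Let $\widehat F(x,y)=(f^\tau x,y)$ be the map induced at the returns of $S$ to $0$, and let $\beta=S'_\tau$. The key point is that the returns of $S$ force approximate returns of $S'$.

\begin{proposition}\label{propsync}
If $d=d'$, there is a measurable $u$ with values in $\ZZ^d$ such that $\beta=u\circ\widehat F-u$ on an $\widehat F$-invariant set of positive measure.
\end{proposition}

\begin{proof}
Suppose not. We will exchange pieces of the first walk which lie at the same place, while their images lie far apart. This will reveal too many repetitions in $y'$.

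\step{Step 1: Common returns are rare.}
The map $(z,v)\mapsto(\widehat Fz,v+\beta(z))$ has no nonzero invariant function $\Theta\in L^2(Z\times\ZZ^d)$. Otherwise we could take for $u(z)$ the lexicographically first maximizer of $|\Theta(z,\cdot)|$. By the mean ergodic theorem, the Birkhoff sums $\beta_j$ satisfy $\sum_{j<J}\rho(|\beta_j|\le R)=o(J)$ for every $R$. The number of visits of $S$ to $0$ before time $n$ has second moment at most $2a_n^2$. Truncating it at a large multiple of $a_n$, we get, for every $R$,
\begin{equation}\label{rare}
\EE\,\#\{(s,t)\in[0,n)^2:S_s=S_t,\ |S'_s-S'_t|\le R\}=o(na_n).
\end{equation}

\step{Step 2: Exchange of blocks.}
Fix a small $\eps$ and the corresponding $\delta$. Choose $\ell$ so that, outside a set of measure $\delta^2/4$, the letter of $\Phi(z)$ at time $0$ is a function of $(x_{-\ell},\dots,x_\ell,y)$.

The integers $T,m,n$ below are powers of $2$. Take $T$ large and $m$ of order $a_T(\log T)^2$, so that $m\le T$ and $a'_m\le\delta a'_T$. Put $T_1=T^{32}$. Finally take $n$ large in terms of $T$, and put $a=a_n$. The constants $C,\kappa$ do not depend on these parameters. Recall that $a'_t$ and $a_t$ have the same order.

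Let $\R$ be an $(a,\log_2T_1)$-sample, so that $Q=T_1^{3/4}/a$. \emph{Select} each dyadic interval of length $T$ inside $\R$ independently with probability $a_T/T_1^{3/4}$. Each dyadic interval of length $T$ in $[0,n)$ is thus selected with probability $a_T/a$. Let $I$ be a random half at scale $m$. All these choices are independent of $z$.

Divide the blocks of length $m$ in $\R\setminus I$ into classes, according to the initial and final positions of $S$. Let $\pi$ permute each class uniformly at random. Obtain $z^3$ from $z$ by writing in each such block $b$ the steps of the block $\pi(b)$. Given the skeleton, the blocks in a class are independent and identically distributed. So $z^3$ has law $\rho$, and it is independent of $\R$, $I$ and the selection.

Let $R$ be $2T$ times the largest norm of a step of $S'$. Call $b$ \emph{close} if the positions of $S'(z)$ at the beginnings of $b$ and of $\pi(b)$ are within $R$ of each other. We count the close blocks.

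The mean number of classes is at most $Cm^2n/a$. So the classes of size at most $T_1^{5/8}$ contain on average at most $Cm^2T_1^{-1/8}Qn$ blocks. By \eqref{rare} and Lemma~\ref{sample}(a), the mean number of close blocks in the larger classes is at most
\[
T_1^{-5/8}Q^2\big(o(na)+CT_1^{-1/4}na\big)\le CT_1^{-1/8}Qn .
\]
Hence the close blocks have mean total length at most $CQn/T$.

Let $w^1$ and $w^3$ be the words of $\Phi(z)$ and $\Phi(z^3)$. On each block $b\subset\R\setminus I$ which is not close, let $w^2$ be a copy of $w^1$ on $\pi(b)$. Elsewhere let $w^2$ be blank. The mean number of mismatches in $\R$ is at most
\[
\big(\delta^2/2+(2\ell+2)/m+C/T\big)Qn\le\delta^2Qn .
\]
Therefore, for all but a proportion $\delta$ of the dyadic intervals $B$ of length $T$, Lemma~\ref{splice} applies to the three words restricted to $B$, conditionally on $B$ being selected. We discard the other intervals. For the remaining selected ones we obtain $\T_B$, $\Delta_B$ and pairs $(t,s)$.

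Each pair says that $y'$ has the same colour at $S'_t$ and at a site visited during some block $\pi(b)$, where $b\subset B$ is not close. By the choice of $R$, these two sites are different. Let $V$ be the set of all the sites $S'_t$ so obtained.

\step{Step 3: The set $V$ is large.}
Let $\mathcal S$ be the union of the selected intervals. Then $\EE|\mathcal S|=na_T/a$. By \eqref{pairs} and Lemma~\ref{sample}(a),
\[
\EE\,\#\{(s,t)\in\mathcal S^2:S'_s=S'_t\}\le\frac{a_T}a\,2na'_T+\Big(\frac{a_T}a\Big)^2Cna\le\frac{Cna_T^2}a .
\]
By the Cauchy--Schwarz inequality, $S'$ visits on average at least $\kappa n/a$ sites during $\mathcal S$. The mean number of selected intervals, multiplied by $r'_T$, is at most $Cn/a$. Hence
\begin{equation}\label{Vlarge}
\EE|V|\ge(\kappa-C\eps)\,n/a .
\end{equation}

\step{Step 4: The repetitions are cheap to describe.}
Let $\mathcal G$ be generated by $x'$, $\R$, $I$, the selection and the $\T_B$. It is independent of $y'$. We form a message $\mathcal M$ in three parts.

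The first part gives the positions of $S$ at the left ends of the intervals of length $T_1$ of $\R$. By Lemma~\ref{sample}(b), it costs at most $CT_1^{-1/5}n/a$.

The second part gives, for each block $b\subset\mathcal S\setminus I$, either $\pi(b)$ or the fact that $b$ is close. Let $s$ be the left end of the interval of length $T_1$ containing $b$. Then $\pi(b)$ lies in an interval of $\R$ whose left end $t$ satisfies $|S_t-S_s|\le CT_1$, and these intervals are known from the first part. Given $b\subset\mathcal S\setminus I$, their mean number is at most
\[
\sum_{t<n}Q(1+\omega(s,t))\,\PP(|S_t-S_s|\le CT_1)\le CT_1^2\,Q\Big(a+a\sum_k2^{-3k/4}a_{2^k}\Big)\le CT_1^3 .
\]
Here we used that the mean number of visits to any site within time $t$ is at most $a_t$. By Jensen's inequality each block costs at most $C\log T$. The second part thus costs at most
\[
C\,\frac{na_T}{am}\log T\le\frac{Cn}{a\log T}.
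\]

The third part consists of the $\Delta_B$, and costs at most $C\eps n/a$. For large $T$ we get
\begin{equation}\label{cheap}
H(\mathcal M\mid\mathcal G)\le C\eps\,n/a .
\end{equation}

Now $\mathcal M$ and $\mathcal G$ determine $V$ and, for each site of $V$, another site with the same colour. The graph of these equalities contains a forest with at least $|V|/2$ edges. Given $\mathcal G$, the equalities along a fixed forest with $j$ edges hold with probability at most $e^{-\kappa j}$, where $e^{-\kappa}<1$ is the largest probability of a colour. So each value of $\mathcal M$ has conditional probability at most $e^{-\kappa|V|/2}$, and
\[
H(\mathcal M\mid\mathcal G)\ge\tfrac\kappa2\,\EE|V| .
\]
For small $\eps$ this contradicts \eqref{Vlarge} and \eqref{cheap}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmobs}]
By \eqref{range}, Proposition~\ref{propent} excludes $d<d'$, and it gives $\s'\le\s$ when $d=d'$.

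Let $d=d'$ and $\zeta=e^{2i\pi/q'}$. We have $\chi'(\beta)=\tau\bmod q'$. The invariant set in Proposition~\ref{propsync} has the form $X\times Y_0$. Fixing a typical $y\in Y_0$, we get
\[
\zeta^\tau=\Theta\circ f^\tau/\Theta,\qquad\Theta=\zeta^{\chi'(u(\cdot,y))}.
\]
The map $f^\tau$ is the shift on the sequence of excursions of the walk, which are independent. Approximate $\Theta$ within $1/4$ in $L^1$ by a function of modulus one of finitely many excursions. Iterating the identity $j$ times then gives $|\EE\zeta^\tau|^{j-C}\ge1/2$ for all large $j$. So $\zeta^\tau$ is constant. This constant is an eigenvalue of a Bernoulli shift, hence equals $1$. Thus $q'$ divides every return time of $S$, and therefore it divides $q$.
\end{proof}

\begin{appendix}
\section{Proofs of the sampling and splicing lemmas}

\begin{proof}[Proof of Lemma~\ref{sample}]
The probability that $t\in\T$ telescopes to $Q$. With $k$ as in the definition of $\omega$, we have
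\[
\PP(s,t\in\T)=Q^2/Q_k\le Q^2(1+\omega(s,t)).
\]
By \eqref{pairs}, the sum in (a) has mean at most
\[
\sum_{k\ge k_0}a2^{-3k/4}\,2na_{2^k}\le C2^{-k_0/4}na .
\]

Let $K$ be the first level with $Q_K=1$, so that $2^K=O(n)$. The positions in (b) are determined by the increments of $S$ over both halves of all the surviving intervals of length $2^k$, $k_0\le k\le K$. At level $k$ there are on average at most $Cn2^{-k}Q_k\le C2^{-k/4}n/a$ such intervals. Each increment has entropy at most $Ck$. Summing over $k$ gives (b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{splice}]
Put $a=a_n$. Note that $a\ge1/\delta$. The parameters $\eta\in(0,1)$, $k_0$ and $\delta$ will be chosen in this order. For a walk $S$, let $\ell(v)$ be the number of its visits to $v$ before time $n$. Call a visited site \emph{$\eta$-light} if $\ell(v)\le\eta a$, and \emph{$\eta$-heavy} otherwise.

\step{Step 1: Light sites.}
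The mean time spent at $\eta$-light sites is at most $\eta ar_n\le2\eta n$. We claim that their mean number is at most $3\sqrt\eta\,r_n$.

A new site is reached at time $t$ with probability $\mu(\tau>t)$, which is nonincreasing in $t$. So $r_n=\EE\min(\tau,n)$, and the times $t>(1-\sqrt\eta)n$ contribute at most $\sqrt\eta\,r_n$ new sites. A site reached earlier is light only if the next $\lfloor\eta a\rfloor$ excursions last at least $\sqrt\eta\,n$ in total. By Markov's inequality, applied to the durations truncated at $n$, this has probability at most $\eta ar_n/(\sqrt\eta\,n)\le2\sqrt\eta$.

\step{Step 2: Heavy sites.}
Let $S$ be independent of $I$, let $G$ be any random set of times, and let $\T$ be an $(a,k_0)$-sample independent of $(S,I,G)$. Say that a visited site is \emph{missed} if it is not visited during $G\cap I\cap\T$. We claim that the mean time spent at missed $\eta$-heavy sites is at most
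\begin{equation}\label{missed}
8\,\EE|[0,n)\setminus G|+C\eta^{-1}(\delta+2^{-k_0/4})\,n .
\end{equation}

Let $\ell_I(v)$ and $\ell_G(v)$ count the visits to $v$ during $I$ and during $I\cap G$. A missed site falls into one of three cases.
\begin{itemize}
\item $\ell_I(v)<\ell(v)/4$. By Chebyshev's inequality, given $S$ this has probability at most $4\sum_b\ell_b(v)^2/\ell(v)^2$, where $\ell_b(v)$ counts the visits during the block $b$. Multiply by $\ell(v)>\eta a$ and sum over $v$. By \eqref{pairs}, the contribution is at most $8na_m/(\eta a)\le8\delta n/\eta$.
\item $\ell_I(v)-\ell_G(v)>\ell(v)/8$. These sites account for at most $8|[0,n)\setminus G|$ units of time.
\item $\ell_G(v)\ge\ell(v)/8$, and none of these visits belongs to $\T$. By Chebyshev's inequality and Lemma~\ref{sample}(a), given $(S,I,G)$ this has probability at most $64\,\ell(v)^{-2}\sum_{S_s=S_t=v}\omega(s,t)$. The contribution is at most $C2^{-k_0/4}n/\eta$.
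\end{itemize}
This proves \eqref{missed}.

\step{Step 3: The pairs.}
Let $\T=(\T_1,\T_2)$ consist of two independent $(a,k_0)$-samples. Call a dyadic interval of length $2^{k_0}$, and each of its elements, \emph{clean} if it contains no mismatch. The mean number of times which are not clean is at most $2^{k_0}\delta n$.

For each interval of length $2^{k_0}$ in $\T_1$ or $\T_2$, let $\Delta$ record whether it is clean, and the position of $S^3$ at its left end. By Lemma~\ref{sample},
\[
H(\Delta\mid\T)\le C2^{-k_0/5}r_n .
\]
On a clean interval, the steps of $w^3$ can be read from $I$ and from the steps of $w^1$ and $w^2$. So the data in the statement determine all the pairs of clean times
\[
t\in\T_1\cap I,\qquad s\in\T_2\setminus I,\qquad S^3_t=S^3_s .
\]
For such a pair, $w^1_t=w^3_t$ and $w^2_s=w^3_s$ have the same colour, since $w^3$ is regular.

Let $G$ be the set of clean times $t$ such that $S^3_t=S^3_s$ for some clean $s\in\T_2\setminus I$. Apply Steps 1 and 2 to $S^3$, $I^c$, $\T_2$ and the set of clean times, with $\eta^2$ in place of $\eta$. This gives
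\[
\EE|[0,n)\setminus G|\le\big(2\eta^2+9\cdot2^{k_0}\delta+C\eta^{-2}(\delta+2^{-k_0/4})\big)n\le3\eta^2n,
\]
provided $k_0$ is large and then $\delta$ is small.

Now apply Steps 1 and 2 to $S^1$, $I$, $\T_1$ and $G$. A site which is not missed equals $S^1_t$ for one of our pairs. By \eqref{missed}, the mean number of missed sites is at most
\[
3\sqrt\eta\,r_n+\frac{25\eta^2n}{\eta a}\le(3\sqrt\eta+25\eta)\,r_n .
\]
Taking $\eta$ small, then $k_0$ large, then $\delta$ small, proves the lemma.
\end{proof}
\end{appendix}

\begin{thebibliography}{99}

\bibitem{Aar} J. Aaronson, Relative complexity of random walks in random sceneries, \emph{Ann. Probab.} 40 (2012).

\bibitem{AD} J. Aaronson and M. Denker, Local limit theorems for partial sums of stationary sequences generated by Gibbs--Markov maps, \emph{Stoch. Dyn.} 1 (2001).

\bibitem{AK} J. Aaronson and M. Keane, Isomorphism of random walks, \emph{Israel J. Math.} 87 (1994).

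\bibitem{Aus} T. Austin, Scenery entropy as an invariant of RWRS processes, arXiv:1405.1468.

\bibitem{Ball} K. Ball, Entropy and $\sigma$-algebra equivalence of certain random walks on random sceneries, \emph{Israel J. Math.} 137 (2003).

\bibitem{Bow} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem{BKS} R. Burton, M. Keane and J. Serafin, Residuality of dynamical morphisms, \emph{Colloq. Math.} 84/85 (2000).

\bibitem{CV} N. Carrasco-Vargas, Isomorphisms and slow entropy of deterministic $[T,T^{-1}]$ systems, arXiv:2609.13589.

\bibitem{DK} G. Deligiannidis and Z. Kosloff, Relative complexity of random walks in random scenery in the absence of a weak invariance principle for the local times, arXiv:1506.00422.

\bibitem{DE} A. Dvoretzky and P. Erd\H os, Some problems on random walk in space, \emph{Proc. Second Berkeley Symposium}, 1951.

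\bibitem{Gui} Y. Guivarc'h, Propri\'et\'es ergodiques, en mesure infinie, de certains syst\`emes dynamiques fibr\'es, \emph{Ergodic Theory Dynam. Systems} 9 (1989).

\bibitem{GH} Y. Guivarc'h and J. Hardy, Th\'eor\`emes limites pour une classe de cha\^\i nes de Markov et applications aux diff\'eomorphismes d'Anosov, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 24 (1988).

\bibitem{HHR} D. Heicklen, C. Hoffman and D. Rudolph, Entropy and dyadic equivalence of random walks on a random scenery, \emph{Adv. Math.} 156 (2000).

\bibitem{dHS} F. den Hollander and J. Steif, Mixing properties of the generalized $T,T^{-1}$-process, \emph{J. Anal. Math.} 72 (1997).

\bibitem{Kal} S. Kalikow, $T,T^{-1}$ transformation is not loosely Bernoulli, \emph{Ann. of Math.} 115 (1982).

\bibitem{KMT} J. Koml\'os, P. Major and G. Tusn\'ady, An approximation of partial sums of independent RV's, and the sample DF. I, \emph{Z. Wahrsch. Verw. Gebiete} 32 (1975).

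\bibitem{Orn} D. Ornstein, Bernoulli shifts with the same entropy are isomorphic, \emph{Adv. Math.} 4 (1970).

\bibitem{OW} D. Ornstein and B. Weiss, Entropy and isomorphism theorems for actions of amenable groups, \emph{J. Anal. Math.} 48 (1987).

\bibitem{PS} F. P\`ene and B. Saussol, Quantitative recurrence for $T,T^{-1}$ transformations, arXiv preprint, October 2023.

\bibitem{Rud} D. Rudolph, Asymptotically Brownian skew products give non-loosely Bernoulli $K$-automorphisms, \emph{Invent. Math.} 91 (1988).

\bibitem{Spi} F. Spitzer, \emph{Principles of random walk}, second edition, Springer, 1976.

\bibitem{Wei} B. Weiss, The isomorphism problem in ergodic theory, \emph{Bull. Amer. Math. Soc.} 78 (1972).

\end{thebibliography}

\end{document}
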